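\documentclass[12pt,centertags,oneside]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[a4paper,width=16.2cm,top=3cm,bottom=3cm]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Cc}{\mathcal{C}}
\newcommand{\Om}{\Omega}
\newcommand{\Omf}{\partial\Omega}
\newcommand{\Omb}{\bar{\Omega}}
\newcommand{\fii}{\varphi}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title[The optimal H\"older exponent]{The optimal H\"older exponent in the Dirichlet problem for complex Monge-Amp\`ere equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Consider the complex Monge-Amp\`ere equation on a bounded strongly hyperconvex Lipschitz domain in $\C^n$, $n\ge2$, with boundary data of class $\Cc^\alpha$, $0<\alpha\le 2$, and with a density in $L^p$, $1<p<\infty$, relative to a Hausdorff-Riesz measure of order $2n-2+\epsilon$. We prove that the solution is H\"older continuous of exponent $\min\{\alpha/2,\epsilon/(nq)\}$, where $1/p+1/q=1$, and that no larger exponent is possible. The result extends to $p=\infty$ when $\alpha\ne2\epsilon/n$. We also obtain the endpoint exponent $2/(nq)$ on compact K\"ahler manifolds.
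\end{abstract}

\maketitle

\section*{Introduction}

Let $\Om\subset\C^n$, $n\geq2$, be a bounded domain carrying a finite Borel measure $\mu$. For $\fii\in\Cc(\Omf)$ and $0\le f\in L^p(\Om,\mu)$ we study the problem
$$
Dir(\Om,\fii,fd\mu):\qquad
\begin{cases}
u\in PSH(\Om)\cap\Cc(\Omb),&\\
(dd^cu)^n=f\,d\mu&\text{in }\Om,\\
u=\fii&\text{on }\Omf.
\end{cases}
$$
Throughout, $q$ is the exponent conjugate to $p$.

Suppose first that $\Om$ is strongly pseudoconvex and $\mu$ is the Lebesgue measure. The problem was solved by Bedford and Taylor \cite{BT76} for continuous $f$, and by Ko{\l}odziej \cite{Ko98} for $f\in L^p$, $p>1$. Guedj, Ko{\l}odziej and Zeriahi \cite{GKZ08} obtained every H\"older exponent below $2/(nq+1)$ when $\fii\in\Cc^{1,1}$ and $f$ is bounded near $\Omf$. More general data are treated in \cite{Ch15,BKPZ16,Ch17,HZ25}, always with exponents below $2/(nq+1)$. An example of Pli\'s \cite{Pl05}, in the form given in \cite{GKZ08}, excludes exponents above $2/(nq)$.

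Charabati \cite{Ch17} considered Hausdorff-Riesz measures of order $2n-2+\epsilon$, $0<\epsilon\le2$, on strongly hyperconvex Lipschitz domains. He obtained the exponents below
$$
\frac{\epsilon}{2(nq+1)}\quad\text{for }\fii\in\Cc^{1,1},\qquad\quad
\frac{\epsilon}{\epsilon+6}\min\Big\{\alpha,\frac{\epsilon}{nq+1}\Big\}\quad\text{for }\fii\in\Cc^{0,\alpha}.
$$
Nguyen \cite{Ng20} later proved H\"older continuity for all measures with a H\"older continuous subsolution.

On compact K\"ahler manifolds, H\"older continuity is due to Ko{\l}odziej \cite{Ko08}, and the exponents below $2/(nq+1)$ were reached in \cite{DDGPKZ14}. Very recently Hu and Zhou \cite{HZ26} obtained all exponents below $2/(nq)$ by means of a twisted K\"ahler-Ricci flow. They report that McCleerey announced the same estimate in November 2026, and they leave open the exponent $2/(nq)$ itself.

We find the best exponent for the Dirichlet problem and show that it is attained. We write $\Cc^\alpha(\Omf)$ for $\Cc^{0,\alpha}(\Omf)$ if $0<\alpha\le1$, and for the space of restrictions to $\Omf$ of functions in $\Cc^{1,\alpha-1}(\C^n)$ if $1<\alpha\le2$.

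\begin{theorem}\label{main1}
Let $\Om\subset\C^n$, $n\ge2$, be a bounded strongly hyperconvex Lipschitz domain and $\mu$ a Hausdorff-Riesz measure of order $2n-2+\epsilon$, $0<\epsilon\le2$. Let $\fii\in\Cc^\alpha(\Omf)$, $0<\alpha\le2$, and $0\le f\in L^p(\Om,\mu)$, $1<p<\infty$. Then the solution $u$ to $Dir(\Om,\fii,fd\mu)$ satisfies
$$
\|u\|_{\Cc^{0,\gamma}(\Omb)}\le C\big(\|\fii\|_{\Cc^\alpha(\Omf)}+\|f\|_{L^p(\Om,\mu)}^{1/n}\big),
\qquad \gamma=\min\Big\{\frac\alpha2,\frac{\epsilon}{nq}\Big\},
$$
where $C$ depends only on $\Om,\epsilon,p,\alpha$ and the constant $C_\mu$ in \eqref{HR}.
\end{theorem}

For all values of $n,\epsilon,p,\alpha$ this exponent is optimal, already on the unit ball (Examples \ref{ex1} and \ref{ex2}). Bounded densities need an additional argument.

\begin{theorem}\label{main2}
Theorem \ref{main1} also holds for $p=\infty$, $q=1$, provided that $\alpha\neq2\epsilon/n$.
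\end{theorem}

If $p=\infty$ and $\alpha=2\epsilon/n$, Theorem \ref{main1} gives every exponent below $\epsilon/n$, and we do not settle the endpoint. This case includes the question of Lipschitz regularity for bounded densities in $\C^2$.

The same method answers the question left open in \cite{HZ26}.

\begin{theorem}\label{main3}
Let $(X,\omega)$ be a compact K\"ahler manifold of dimension $n\ge2$, and let $0\le f\in L^p(X,\omega^n)$, $1<p<\infty$, with $\int_Xf\omega^n=\int_X\omega^n$. Then the bounded $\omega$-plurisubharmonic solution of $(\omega+dd^cu)^n=f\omega^n$, $\sup_Xu=0$, is H\"older continuous of exponent $2/(nq)$. Its H\"older norm is bounded in terms of $X,\omega,p$ and $\|f\|_{L^p}$.
\end{theorem}

As in \cite{GKZ08,Ch17} we compare $u$ with its averages, and as in \cite{Ko98,EGZ09} we iterate over level sets. However, we use neither the total mass of $\Delta u$ nor the stability estimate. We average over discs in one complex direction, at a scale where the H\"older seminorm is almost attained. Where the average is much larger than $u$, it has a large Laplacian in that direction. Adding a plurisubharmonic (psh) function of the other $n-1$ variables turns this Laplacian into Monge-Amp\`ere mass. The comparison principle then bounds the areas of the slices of the level sets in every $L^r$, $r<\infty$. Since a nonempty slice cannot be too small, the iteration closes with no loss in the exponent.

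A pointwise lower bound for the determinant in terms of the trace plays a related role in \cite{HZ26}, and slicing is used for Moser-Trudinger inequalities in \cite{DMV20}. Theorems \ref{main2} and \ref{main3} also use Kiselman's transform, in the spirit of \cite{DDGPKZ14}, and Theorem \ref{main2} uses holomorphic peak functions as in Demailly's approximation theorem \cite{De92}.

\section{Existence of solutions and boundary behaviour}

Following \cite{Ch15,Ch17}, a bounded domain $\Om$ is {\it strongly hyperconvex Lipschitz} if there is a Lipschitz psh function $\rho$ near $\Omb$ such that $\Om=\{\rho<0\}$, $\Omf=\{\rho=0\}$ and $\rho-|z|^2$ is psh in $\Om$. Such a domain is pseudoconvex. We write $|E|$ or $V_{2n}(E)$ for the Lebesgue measure of $E$, and $\Om_t=\{z\in\Om:\dist(z,\Omf)>t\}$.

\begin{definition}
A finite Borel measure $\mu$ on $\Om$, extended by zero, is a {\it Hausdorff-Riesz measure} of order $2n-2+\epsilon$ if
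\begin{equation}\label{HR}
\mu(B(z,r))\le C_\mu r^{2n-2+\epsilon},\qquad z\in\C^n,\ r>0.
\end{equation}
\end{definition}

As $\Om$ is bounded, this is equivalent to the definition in \cite{Ch17}. By homogeneity we may assume in Theorems \ref{main1} and \ref{main2} that $\|\fii\|_{\Cc^\alpha}\le1$ and $\|f\|_{L^p(\mu)}\le1$. Then $\nu=fd\mu$ satisfies
\begin{equation}\label{nu}
\nu(E)\le\mu(E)^{1/q}\quad\text{for all Borel sets }E.
\end{equation}
This is the only property of $f$ that we use, so Theorem \ref{main1} holds for weak $L^p$ densities too.

We rely on the following known facts.

\smallskip
\noindent{\bf (A)} \cite{BT76,BT82} Let $u,v$ be bounded psh functions on a bounded open set, with $\liminf(u-v)\ge0$ at the boundary. Then $\int_{\{u<v\}}(dd^cv)^n\le\int_{\{u<v\}}(dd^cu)^n$. If also $(dd^cv)^n\ge(dd^cu)^n$, then $v\le u$. The Monge-Amp\`ere operator is continuous under uniform convergence.

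\smallskip
\noindent{\bf (B)} \cite{Bl96,Ch15} On a strongly hyperconvex Lipschitz domain, $Dir(\Om,\fii,g\,dV_{2n})$ has a solution whenever $\fii\in\Cc(\Omf)$ and $0\le g\in\Cc(\Omb)$.

\smallskip
\noindent{\bf (C)} \cite{Ko98} If $B\subset\C^m$ is a ball, $m\ge1$, and $0\le g\in L^r(B)$ with $r>1$, then $Dir(B,0,g\,dV_{2m})$ has a solution $U$, and $\|U\|_\infty\le C(B,r)\|g\|_{L^r}^{1/m}$.

\smallskip
\noindent{\bf (D)} Let $\nu$ have bounded density, be carried by $\bar B(0,1)$, and satisfy \eqref{nu} for some $\mu$ as in \eqref{HR}. Then the solution to $Dir(B(0,3),0,\nu)$ is bounded by a constant depending only on $n,\epsilon,q,C_\mu$. This is the uniform estimate of \cite{Ko98}, combined with the inequality $\mu(E)\le C\,\mathrm{Cap}(E,B(0,3))^{2q}$ for $E\subset\bar B(0,1)$; see \cite[Corollary 5.2]{Z04} and \cite[Section 1]{Ch17}.

\smallskip
The boundary estimate comes from solving the equation on small balls, as in \cite{HZ25}. Here we sum the resulting barriers over all scales.

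\begin{lemma}\label{boundary}
Let $\nu$ have bounded density and satisfy \eqref{nu}, let $\|\fii\|_{\Cc^\alpha}\le1$, and let $u$ solve $Dir(\Om,\fii,\nu)$. Suppose that
\begin{equation}\label{gamma1}
0<\gamma_1<1,\qquad \gamma_1\le\min\Big\{\frac\alpha2,\frac{2n-2+\epsilon}{2nq}\Big\}.
\end{equation}
Then there is $K_0$, depending only on $\Om,\epsilon,q,\alpha,\gamma_1,C_\mu$, such that
\begin{equation}\label{bdry}
|u(z)-u(\xi)|\le K_0|z-\xi|^{\gamma_1},\qquad z\in\Omb,\ \xi\in\Omf.
\end{equation}
\end{lemma}

\begin{proof}
Fix $\xi$ and put $\tau(z)=|z-\xi|^2-\rho(z)$. Then $-\tau$ and $-\tau^{\alpha/2}$ are psh in $\Om$, and $|z-\xi|^2\le\tau\le C|z-\xi|$ on $\Omb$. Let $t_j=2^{-j}\max_{\Omb}\tau$ for $j\ge0$, and let $\nu_j$ be the restriction of $\nu$ to $\Om\cap\{t_j/2<\tau\le t_j\}$. This measure is carried by $\bar B(\xi,\sqrt{t_j})$. Let $U_j$ solve $Dir(B(\xi,3\sqrt{t_j}),0,\nu_j)$.

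Under $z\mapsto(z-\xi)/\sqrt{t_j}$, the image of $t_j^{-(2n-2+\epsilon)/2}\mu$ still satisfies \eqref{HR}. Hence (D) gives
$$
\|U_j\|_\infty\le Ct_j^{(2n-2+\epsilon)/(2nq)}\le m_j:=C't_j^{\gamma_1}.
$$
With $s=\tau/t_j$, define on $\Omb$
$$
b_j=\begin{cases}\max\{-4m_js,\ U_j-m_js,\ -3m_j\}&\text{where }s<4,\\ -3m_j&\text{where }s>3.\end{cases}
$$
The two formulas agree on the overlap, so $b_j$ is continuous and psh. On $\{1/3<s<2\}$ it equals $U_j-m_js$, so $(dd^cb_j)^n\ge\nu_j$. Also $-4m_j\min\{s,1\}\le b_j\le0$. Thus $b=\sum_jb_j$ converges uniformly, $(dd^cb)^n\ge\nu$, and, since $0<\gamma_1<1$,
$$
0\ge b\ge-C\sum_jt_j^{\gamma_1}\min\{\tau/t_j,1\}\ge-C\tau^{\gamma_1}.
$$
There is a real affine function $l$ with $l(\xi)=\fii(\xi)$, $|\nabla l|\le C$ and $|\fii-l|\le C|z-\xi|^\alpha$ on $\Omf$. The comparison and maximum principles give
$$
l-C\tau^{\alpha/2}+b\le u\le l+C\tau^{\alpha/2},
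$$
and \eqref{bdry} follows.
\end{proof}

The next lemma reduces our problem to an a priori estimate.

\begin{lemma}\label{approx}
Let $\nu$ be a measure on $\Om$ satisfying \eqref{nu}, let $\|\fii\|_{\Cc^\alpha}\le1$, and let $\gamma_1$ satisfy \eqref{gamma1}. There are measures $\nu_k,\mu_k$, satisfying \eqref{nu} and \eqref{HR} with a constant independent of $k$, such that $\nu_k\to\nu$ weakly in $\Om$ and $Dir(\Om,\fii,\nu_k)$ has a solution $u_k\in\Cc^{0,\gamma_1}(\Omb)$. The $u_k$ satisfy \eqref{bdry} with $K_0$ independent of $k$.
\end{lemma}

\begin{proof}
Take a ball $B\supset\Omb$ and standard mollifiers $\chi_k$. Put
$$
\nu_k=\nu*\chi_k+k^{-1}V_{2n}|_B,\qquad\mu_k=C(\mu*\chi_k+V_{2n}|_B).
$$
By Jensen's inequality, $(\nu*\chi_k)(E)\le(\mu*\chi_k)(E)^{1/q}$. So \eqref{nu} holds for a suitable $C=C(B,q)$, and \eqref{HR} is clear. The solution $u_k$ exists by (B) and satisfies \eqref{bdry} by Lemma \ref{boundary}.

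We now use Walsh's translation argument \cite{Wa68}. The density $g$ of $\nu_k$ is smooth and positive in $B$. Hence $g(z)\le(1+L|\zeta|)^ng(z+\zeta)$ for $z,z+\zeta\in\Omb$, with $L$ depending on $k$. By \eqref{bdry} and (A),
$$
(1+L|\zeta|)u_k(z+\zeta)-L|\zeta|\,\|u_k\|_\infty-K_0|\zeta|^{\gamma_1}\le u_k(z)\quad\text{on }\Om\cap(\Om-\zeta).
$$
Thus $u_k\in\Cc^{0,\gamma_1}(\Omb)$.
\end{proof}

If the $u_k$ are bounded in $\Cc^{0,\gamma}(\Omb)$, a subsequence converges uniformly. By (A), the limit is the unique solution to $Dir(\Om,\fii,\nu)$, and it obeys the same bound.

\section{Preliminaries}

In this section $\Om\subset\C^n$ is any bounded domain, $0<\gamma<1$, and $u\in PSH(\Om)\cap\Cc^{0,\gamma}(\Omb)$. Write $z=(z_1,z')$, let $e_1$ be the first basis vector, and let $\Delta_1$ be the Laplacian in $z_1$. Relations involving $\Delta_1$ are meant in the sense of distributions on each line $\{z'=\mathrm{const}\}$.

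For $z\in\overline{\Om_t}$, let $m(z,t)$ and $\hat u_t(z)$ be the means of $\zeta\mapsto u(z+\zeta e_1)$ over the circle $|\zeta|=t$ and over the disc $|\zeta|<t$. Let $2\pi\lambda(z,t)$ be the mass of its Laplacian in that disc. Then $\hat u_t$ is psh in $\Om_t$, $u\le\hat u_t\le m(\cdot,t)$, $\lambda$ is nondecreasing in $t$, and
\begin{equation}\label{jensen}
m(z,t)-m(z,t')=\int_{t'}^t\lambda(z,s)\frac{ds}s,\qquad\Delta_1\hat u_t=\frac{2\lambda(\cdot,t)}{t^2}.
\end{equation}

\begin{lemma}\label{scale}
Suppose that the $\gamma$-H\"older seminorm of $u$ is at most $K$, and let $0<\kappa\le1$. There are $c>0$ and $\Lambda\ge4$, depending only on $\gamma$ and $\kappa$, with the following properties.
\begin{enumerate}
\item If $z\in\Om_t$ and $\hat u_t(z)-u(z)\ge\kappa Kt^\gamma$, then $\lambda(z,t)\ge cKt^\gamma$.
\item If $d>0$, $\delta=\Lambda d$, $x\in\Om_\delta$ and $|u(x+de_1)-u(x)|\ge\kappa Kd^\gamma$, then $\hat u_\delta(x)-u(x)\ge cK\delta^\gamma$.
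\end{enumerate}
\end{lemma}

\begin{proof}
(1) Take $\theta^\gamma=\kappa/2$. By \eqref{jensen},
$$
\kappa Kt^\gamma\le m(z,t)-u(z)\le K(\theta t)^\gamma+\lambda(z,t)\log(1/\theta).
$$

(2) Put $y=x+de_1$ and $t=\delta/4$. The symmetric difference of the discs of radius $t$ about $x$ and $y$ has area at most $4td$, and $|u-u(x)|\le2Kt^\gamma$ on both discs. Therefore
$$
|\hat u_t(x)-\hat u_t(y)|\le3Kdt^{\gamma-1}=3(4/\Lambda)^{1-\gamma}Kd^\gamma\le\tfrac\kappa2Kd^\gamma
$$
for a suitable $\Lambda$. Since $\hat u_t-u\ge0$, this difference is at least $\frac\kappa2Kd^\gamma$ at $x$ or at $y$. Both discs lie in the disc of radius $\delta/2$ about $x$, so (1), with a smaller $\kappa$, gives $\lambda(x,\delta/2)\ge cK\delta^\gamma$. Now average the inequality $m(x,s)-u(x)\ge\lambda(x,\delta/2)\log(2s/\delta)$ over $\delta/2<s<\delta$.
\end{proof}

For the rest of the section fix $\delta,\eta>0$, $1\le q<\infty$ and a measure $\mu$ satisfying \eqref{HR}. Assume that
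\begin{equation}\label{normal}
|u(z)-u(\tilde z)|\le\Big(\frac{|z-\tilde z|}\delta\Big)^\gamma,\qquad
\int_E(dd^cu)^n\le\eta\,\big(\delta^{-\epsilon}\mu(E)\big)^{1/q}
\end{equation}
for all $z,\tilde z\in\Omb$ and all Borel sets $E\subset\Om$.

\begin{definition}
A function $v\in PSH(\Om)\cap\Cc(\Omb)$ is {\it admissible} if $0\le v-u\le1$ in $\Om$ and $v=u$ outside $\Om_\delta$. For such $v$ and $s\ge0$ we put $D_s=\{v-u>s\}$ and
$$
A_s(z')=\delta^{-2}\,\mathrm{area}\{z_1:(z_1,z')\in D_s\},\qquad a(s)=\int_{\C^{n-1}}A_s=\delta^{-2}|D_s|.
$$
\end{definition}

\begin{lemma}\label{slices}
Let $v$ be admissible. Suppose that $\Delta_1v\ge\delta^{-2}w$ in $D_0$, where $w\ge0$ is bounded and continuous. Put
$$
A^w_s(z')=\delta^{-2}\int_{\{z_1:(z_1,z')\in D_s\}}w\,dV_2 .
$$
Then for $s\ge0$, $0<h\le1$ and $1\le r<\infty$,
\begin{align}
a(s+h)&\le Ch^{-N}\int_{\C^{n-1}}A_s^r,\label{gap}\\
\|A^w_{s+2h}\|_{L^r(\C^{n-1})}&\le C\eta\,h^{-N}a(s)^{1/q},\label{key}
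\end{align}
where $C$ and $N$ depend only on $n,\epsilon,q,\gamma,r,C_\mu$ and $\diam\Om$.
\end{lemma}

\begin{proof}
Let $z\in D_{s+h}$ and $\varrho=\delta(h/2)^{1/\gamma}$. Consider either the ball $B(z,\varrho)$ or the disc of radius $\varrho$ about $z$ in the direction $e_1$. The mean of $v$ over it is at least $v(z)$, and the mean of $u$ is at most $u(z)+h/2$. So the mean of $v-u$ is at least $s+h/2$. As $v-u\le s+\mathbf 1_{D_s}$, the set $D_s$ fills a proportion at least $h/2$ of the ball, and also of the disc.

The statement about discs shows that $A_s(z')\ge\pi(h/2)^{1+2/\gamma}$ whenever $A_{s+h}(z')>0$. Hence $A_{s+h}\le Ch^{-N}A_s^r$, which gives \eqref{gap}.

Integrate the statement about balls over $z\in D_{s+h}$ with respect to $\mu$. Fubini's theorem gives
$$
\frac h2|B(0,\varrho)|\,\mu(D_{s+h})\le\int_{D_s}\mu(B(y,\varrho))\,dV_{2n}(y)\le C_\mu\varrho^{2n-2+\epsilon}|D_s|.
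$$
So $\delta^{-\epsilon}\mu(D_{s+h})\le Ch^{-N}a(s)$, and by \eqref{normal}
\begin{equation}\label{mass}
\int_{D_{s+h}}(dd^cu)^n\le C\eta\,h^{-N}a(s)^{1/q}.
\end{equation}

Let $B'\subset\C^{n-1}$ be a ball of radius $2\diam\Om$ containing the projection of $\Omb$. By H\"older's inequality on $B'$ it suffices to prove \eqref{key} for $r>1$. Let $g\ge0$ be continuous on $\bar B'$, with norm at most $1$ in $L^{r/(r-1)}(B')$. By (C) in dimension $n-1$, there is a continuous psh function $\phi$ on $B'$ with
$$
-1\le\phi\le0,\qquad(dd^c\phi)^{n-1}=c\,g\,dV_{2n-2},
$$
where $c>0$ does not depend on $g$. Regard $\phi$ as a function on $\Om$. For a test function $\chi\ge0$ supported in $D_0$,
$$
\int\chi\,dd^cv\wedge(dd^c\phi)^{n-1}=c'\int v\,(\Delta_1\chi)\,g(z')\,dV_{2n}\ge c'\delta^{-2}\int\chi\,w\,g(z')\,dV_{2n}.
$$
Consequently, in $D_0$,
$$
(dd^c(v+h\phi))^n\ge h^{n-1}dd^cv\wedge(dd^c\phi)^{n-1}\ge c'h^{n-1}\delta^{-2}w\,g(z')\,dV_{2n}.
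$$
The set $G=\{u+s+h<v+h\phi\}$ satisfies $D_{s+2h}\subset G\subset D_{s+h}\Subset\Om$. By (A),
$$
c'h^{n-1}\int_{B'}A^w_{s+2h}\,g\le\int_G(dd^c(v+h\phi))^n\le\int_{D_{s+h}}(dd^cu)^n.
$$
Taking the supremum over $g$ and using \eqref{mass}, we obtain \eqref{key}.
\end{proof}

All three theorems will be deduced from the following statement.

\begin{proposition}\label{core}
Assume \eqref{normal}. Let $0<\kappa\le1$ and let $v$ be admissible, with $\max(v-u)\ge\kappa$. Suppose that one of the following holds:
\begin{enumerate}
\item[(i)] $q>1$ and $\Delta_1v\ge\kappa\delta^{-2}$ in $D_0$;
\item[(ii)] $q=1$ and there is a continuous function $Q\ge\kappa$ on $D_0$ such that $\int_{D_0}Q\,dV_{2n}\le\delta^2/\kappa$ and $\Delta_1v\ge\kappa\delta^{-2}Q^{-1/4}$ in $D_0$.
\end{enumerate}
Then $\eta\ge c$, where $c>0$ depends only on $n,\epsilon,q,\gamma,\kappa,C_\mu$ and $\diam\Om$.
\end{proposition}

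\begin{proof}
We may assume $\eta\le1$. We claim that
\begin{equation}\label{claim}
a(\kappa/4)\le C,\qquad a(s+h)\le C\eta^2h^{-N}a(s)^2\quad(s\ge0,\ 0<h\le1).
\end{equation}

In case (i) take $w=\kappa$. With $t_j=2^{-j}\kappa/4$, inequality \eqref{key} for $r=1$ gives $a(t_j)\le C2^{jN}a(t_{j+1})^{1/q}$. Hence
$$
a(t_0)\le\prod_{j=0}^{J-1}(C2^{jN})^{q^{-j}}\cdot\big(\delta^{-2}|\Om|\big)^{q^{-J}}.
$$
Since $q>1$, letting $J\to\infty$ proves the first part of \eqref{claim}. The second part follows from \eqref{gap} and \eqref{key} with $r=2q$ and $h/3$ in place of $h$.

In case (ii) we have $a(0)\le\kappa^{-2}$. Take $w=\kappa Q^{-1/4}$, so that $\|A^Q_0\|_{L^1}\le1/\kappa$. H\"older's inequality on each line gives $A_s\le C(A^w_s)^{4/5}(A_0^Q)^{1/5}$. By the Cauchy-Schwarz inequality,
$$
\int A_s^{5/2}\le C\|A^w_s\|_{L^4}^2\,\|A^Q_0\|_{L^1}^{1/2}\le C\|A^w_s\|_{L^4}^2.
$$
Now \eqref{gap} with $r=5/2$ and \eqref{key} with $r=4$ complete the proof of \eqref{claim}.

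Put $s_j=\kappa/2-2^{-j}\kappa/4$. By \eqref{claim}, $a(s_{j+1})\le C_1\eta^22^{jN}a(s_j)^2$. If $C_1\eta^2a(s_0)\le2^{-N}$, induction gives $a(s_j)\le2^{-jN}a(s_0)$, so $a(\kappa/2)=0$. This is impossible, because $D_{\kappa/2}$ is a nonempty open set. Thus $C_1\eta^2a(s_0)>2^{-N}$, and $a(s_0)\le C$ yields the result.
\end{proof}

\section{Proofs of main results}

Below, $C$ and $c$ denote positive constants depending only on the data listed in the theorems.

\begin{proof}[\bf Proof of Theorem \ref{main1}]
We have $\gamma<1$ and $\epsilon\le2n-2$, so $\gamma_1=\gamma$ satisfies \eqref{gamma1}. We keep the two symbols distinct in Step 1, which will be used again with $\gamma_1>\gamma$.

\smallskip
{\it Step 1: choice of the scale.} By Lemma \ref{approx} and the remark after it, we may assume that $u\in\Cc^{0,\gamma}(\Omb)$, that $(dd^cu)^n$ satisfies \eqref{nu}, and that \eqref{bdry} holds. In particular $\|u\|_\infty\le C$. Let $K$ be the $\gamma$-H\"older seminorm of $u$. We must bound $K$, so we may suppose that it exceeds any given constant.

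Choose $x\ne y$ in $\Omb$ with $|u(x)-u(y)|\ge\frac12K|x-y|^\gamma$. After a unitary change of coordinates, $y=x+de_1$ with $d>0$. Put $\delta=\Lambda d$, with $\Lambda$ as in Lemma \ref{scale}. Since $u$ is bounded, $\delta\le CK^{-1/\gamma}$ is as small as we wish. If $x\notin\Om_\delta$, then \eqref{bdry} gives $|u(x)-u(y)|\le Cd^\gamma$, so $K\le C$. Hence we may assume $x\in\Om_\delta$.

Replace $u$ by $(u-u(x))/(K\delta^\gamma)$. Since $n\gamma\le\epsilon/q$ and $\delta\le1$, the new function satisfies \eqref{normal} with
\begin{equation}\label{eta}
\eta=K^{-n}.
\end{equation}
We have $0\le\hat u_\delta-u\le1$. By Lemma \ref{scale} there are constants $\kappa,c_0\in(0,1)$ such that
\begin{equation}\label{curv}
\hat u_\delta(x)-u(x)\ge\kappa,\qquad\lambda(\cdot,\delta)\ge c_0\ \text{ on }\Om_\delta\cap\{\hat u_\delta-u\ge\kappa/2\}.
\end{equation}
Put $R=\delta^{\gamma/\gamma_1}\ge\delta$. By \eqref{bdry}, for $K$ large,
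\begin{equation}\label{osc}
\operatorname*{osc}_{\Omb\cap\bar B(z,R)}u\le\frac{4K_0}K<\frac\kappa2\qquad\text{if }z\in\Omb\setminus\Om_R.
\end{equation}

\smallskip
{\it Step 2: conclusion.} Here $R=\delta$. Set $v=\max\{\hat u_\delta-\kappa/2,u\}$ in $\Om_\delta$ and $v=u$ elsewhere. By \eqref{osc}, $v=u$ near $\Omf_\delta$, so $v$ is admissible. By \eqref{curv} and \eqref{jensen}, $v(x)-u(x)\ge\kappa/2$ and $\Delta_1v\ge2c_0\delta^{-2}$ in $\{v>u\}$. Proposition \ref{core}(i) and \eqref{eta} give $K\le C$.
\end{proof}

For $q=1$ the first iteration in Proposition \ref{core} is not available. We replace it by a holomorphic function that confines the level sets to a set of volume $O(\delta^2)$. We use three classical theorems.
\begin{itemize}
\item \cite[Theorem 4.4.2]{Ho90} If $\Phi$ is subharmonic on an open subset of $\C$ and $\int|g|^2e^{-\Phi}<\infty$, then $\partial U/\partial\bar\zeta=g$ has a solution with $\int|U|^2e^{-\Phi}(1+|\zeta|^2)^{-2}\le C\int|g|^2e^{-\Phi}$.
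\item \cite{OT87} If $\Phi$ is psh on a bounded pseudoconvex open set $G$ and $L$ is a complex line, then a holomorphic function $F_0$ on $G\cap L$ with $\int_{G\cap L}|F_0|^2e^{-\Phi}<\infty$ has a holomorphic extension $F$ with $\int_G|F|^2e^{-\Phi}\le C(n,\diam G)\int_{G\cap L}|F_0|^2e^{-\Phi}$.
\item \cite{Ki78} If $\Psi(z,s)$ is psh on the product of an open set with a vertical strip or half-plane, and is independent of $\operatorname{Im}s$, then $\inf_s\Psi(z,s)$ is psh.
\end{itemize}

\begin{proof}[\bf Proof of Theorem \ref{main2}]
If $\alpha<2\epsilon/n$, apply Theorem \ref{main1} with a large finite $p$. So let $\gamma=\epsilon/n<\alpha/2$. Then $\epsilon<n\le2n-2$, and we can fix $\gamma_1>\gamma$ satisfying \eqref{gamma1} with $q=1$. Carry out Step 1 above. By \eqref{curv} and \eqref{osc} we have $x\in\Om_R$. The number
$$
\ell:=\log(R/\delta)=(1-\gamma/\gamma_1)\log(1/\delta)
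$$
is as large as we wish. In particular $R>2\delta$.

\smallskip
{\it Step 1: a peak function.} Let $\varrho=\delta(\kappa/4)^{1/\gamma}$. By \eqref{normal}, $\hat u_\delta-u\ge\kappa/2$ on $B(x,\varrho)$. So, by \eqref{curv} and \eqref{jensen}, the subharmonic function $\psi(\zeta)=\hat u_\delta(x+\varrho\zeta e_1)$ has Laplacian at least $c$ on the unit disc. It is defined on $G=\{\zeta:x+\varrho\zeta e_1\in\Om_\delta\}$.

Let $P(\zeta)=|\zeta|^2$ for $|\zeta|\le1$ and $P(\zeta)=1+\log|\zeta|^2$ for $|\zeta|\ge1$. Then $\Delta P=4\cdot\mathbf 1_{\{|\zeta|<1\}}$ and $e^P\ge1+|\zeta|^2$. For a suitable constant $k\ge1$, the function $\Phi=k\psi-3P$ is subharmonic on $G$. Since $u(x)=0$, we have $|\Phi|\le C$ on the unit disc.

Take a cut-off function $\chi$ supported in the unit disc and equal to $1$ near $0$. Solve $\bar\partial U=\bar\partial\chi$ on $G$ with the weight $\Phi+\log|\zeta|^2$. Then $U(0)=0$. So $F_0=\chi-U$ is holomorphic, $F_0(0)=1$, and
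$$
\int_G|F_0|^2e^{-k\psi}\le\int_G|F_0|^2e^{-\Phi}(1+|\zeta|^2)^{-3}\le C.
$$
Returning to the variable $z_1$ multiplies this integral by $\varrho^2\le\delta^2$. Extend $F_0$ to the pseudoconvex set $\Om_\delta$ with the weight $k\hat u_\delta$. Since $0\le\hat u_\delta-u\le1$, the extension $F$ satisfies $\int_{\Om_\delta}|F|^2e^{-ku}\le C\delta^2$. Put
$$
Q=|F|^2e^{-ku}+\delta^2 .
$$
Then $Q$ is continuous and $ku+\log Q=\log(|F|^2+\delta^2e^{ku})$ is psh. Moreover
\begin{equation}\label{Q}
Q(x)\ge1,\qquad\int_{\Om_\delta}Q\le C\delta^2,\qquad Q\le C\delta^{2-2n}\le\delta^{-2n}\ \text{ on }\Om_{2\delta}.
\end{equation}
The last bound is the mean value inequality for $|F|^2$ on balls of radius $\delta$, on which $u$ oscillates by at most $2$.

\smallskip
{\it Step 2: two auxiliary functions.} On $\overline{\Om_R}$ define the continuous function
$$
W_1(z)=\min_{\delta\le t\le R}\{m(z,t)-u(z)-c_0\log(t/\delta)\}.
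$$
By Kiselman's theorem, $u+W_1$ is psh in $\Om_R$. Taking $t=\delta$ gives $W_1\le1$. Since $\lambda(x,\delta)\ge c_0$, we have $W_1(x)\ge0$. From \eqref{osc} and \eqref{jensen} we get
\begin{gather}
W_1\le1-c_0\ell\quad\text{on }\Omf_R,\label{W1a}\\
W_1(z)\le1-\tfrac{c_0}2\log(t/\delta)\quad\text{if }\delta\le t\le R\text{ and }\lambda(z,t)\le c_0/2.\label{W1b}
\end{gather}

Next let $J$ be the largest integer with $2^J\delta\le R$, and put
$$
W_2=\sum_{j=0}^J\beta_j(\hat u_{2^j\delta}-u),\qquad \beta_j=2^{-j}\Big/\sum_{i=0}^J2^{-i}.
$$
Then $u+W_2$ is psh in $\Om_R$, and $0\le W_2\le\sum_j2^{-j(1-\gamma)}\le C$. By \eqref{jensen},
\begin{equation}\label{W2}
\Delta_1(u+W_2)\ge\delta^{-2}\max_{0\le j\le J}8^{-j}\lambda(\cdot,2^j\delta).
\end{equation}

\smallskip
{\it Step 3: the admissible function.} Fix
$$
\theta=\min\Big\{\frac1k,\ \frac{c_0}{24},\ \frac{c_0}{8n}\Big(1-\frac\gamma{\gamma_1}\Big)\Big\},\qquad W=\frac13(W_1+W_2+\theta\log Q).
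$$
Since $k\theta\le1$, the function $u+W$ is psh in $\Om_R$. Also $W^*:=\max_{\overline{\Om_R}}W\ge W(x)\ge0$.

On $S=\{z\in\overline{\Om_R}:W(z)\ge-1\}$ we have $W_1+\theta\log Q\ge-C$. Together with $W_1\le1$ and \eqref{Q}, this gives
\begin{equation}\label{onS}
Q\ge c,\qquad W_1\ge-C-\theta\log Q\ge-C-c_0\ell/4\qquad\text{on }S.
\end{equation}
As $\ell$ is large, \eqref{W1a} shows that $S$ does not meet $\Omf_R$. Hence the function $v$ equal to $u+\max\{W-W^*+1,0\}$ in $\Om_R$ and to $u$ elsewhere is admissible. It satisfies $\max(v-u)=1$ and $D_0=\{v>u\}\subset S$.

For $z\in D_0$, let $j$ be the least integer with $j\log2>2(1-W_1(z))/c_0$. By \eqref{onS}, $0<j\log2\le C+\ell/2\le\ell$, so $j\le J$. By \eqref{W1b}, $\lambda(z,2^j\delta)>c_0/2$. Now \eqref{W2} and \eqref{onS} give, in $D_0$,
$$
\Delta_1v\ge\tfrac13\Delta_1(u+W_2)\ge c\,\delta^{-2}e^{6W_1/c_0}\ge c\,\delta^{-2}Q^{-6\theta/c_0}\ge c\,\delta^{-2}Q^{-1/4}.
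$$
Thus Proposition \ref{core}(ii) applies, and \eqref{eta} gives $K\le C$.
\end{proof}

On a compact manifold there is no boundary estimate. Instead we maximize over all charts at once, in order to find an admissible function in one of them.

\begin{proof}[\bf Proof of Theorem \ref{main3}]
Let $\gamma=2/(nq)$. Approximate $f$ in $L^p$ by smooth positive densities of the same mass. The corresponding solutions are smooth \cite{Y78} and uniformly bounded \cite{Ko98}. By the Arzel\`a-Ascoli theorem and the uniqueness of the solution \cite{Ko03}, it suffices to bound their H\"older seminorms. So assume that $u$ is smooth and $\|u\|_\infty\le C$.

Take finitely many charts, each identified with a neighbourhood of $\bar B(0,3)$, whose unit balls cover $X$ and on which $\omega=dd^c\rho_i$. Put $u_i=u+\rho_i$. Let $K$ be the largest of the $\gamma$-H\"older seminorms of the $u_i$ on $\bar B(0,3)$, and suppose that $K$ is large. There are $x\neq y$ in $X$ with $u(y)-u(x)\ge cK\dist(x,y)^\gamma$, and these points are close because $u$ is bounded. In a chart $j$ whose unit ball contains $x$, with $d=|x-y|$, we get
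$$
u_j(y)-u_j(x)\ge M_0:=c_1Kd^\gamma
$$
for a constant $c_1>0$. In particular $M_0\le C$.

\smallskip
{\it Step 1: choice of the chart.} Let $L\ge1$ be a constant to be fixed, and put $b=M_0/L$ and $R=e^Ld$. Once $L$ is fixed and $K$ is large, $R$ is small and $R\le b$. For $|z|\le2$ define
$$
G_i(z)=\inf_{0<t\le R}\Big\{\max_{\bar B(z,t)}u_i-u_i(z)+b\log(R/t)\Big\}.
$$
The function $G_i$ is continuous and nonnegative, and $u_i+G_i$ is psh by Kiselman's theorem. Considering $t\ge d$ and $t\le d$ separately, we see that $G_j(x)\ge M_0$.

Suppose a point lies in $\bar B(0,2)$ in two charts $i$ and $l$. The ball of radius $t/C$ about it in the first chart is contained in the ball of radius $t$ in the second, and $\rho_i,\rho_l$ are Lipschitz. Hence, at that point,
$$
G_i\le G_l+b\log C+CR\le G_l+C_1b,
$$
with $C_1$ independent of $L$. Choose $C_2$ so that every $C_2\rho_i-C_1|z|^2$ is psh, and take $L$ so large that $C_2b\le1/2$. Put
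$$
H_i=(1-C_2b)G_i-C_2bu-C_1b|z|^2 .
$$
Then $u_i+H_i=(1-C_2b)(u_i+G_i)+b(C_2\rho_i-C_1|z|^2)$ is psh.

Let $H^*=H_i(z_0)$ be the maximum of these functions over all charts and all $|z|\le2$. Every point lies in the unit ball of some chart $l$, so
\begin{equation}\label{edge}
H_i\le H_l+2C_1b-\tfrac94C_1b\le H^*-\tfrac14C_1b\qquad\text{for }3/2\le|z|\le2.
\end{equation}
Moreover $M_0/2-Cb\le H_j(x)\le H^*\le G_i(z_0)+Cb$, with $C$ independent of $L$. We now fix $L$ so large that this forces $G_i(z_0)\ge M_0/4$.

\smallskip
{\it Step 2: conclusion.} Taking $t=R$ in the definition of $G_i$, we find $y_0$ with $|y_0-z_0|\le R$ and
$$
u_i(y_0)-u_i(z_0)\ge M_0/4\ge cK|y_0-z_0|^\gamma .
$$
Make a unitary change of coordinates and apply Lemma \ref{scale}(2) on $\Om=B(0,3)$. We obtain $0<\delta\le CR$ and a constant $\kappa\in(0,1)$ such that, with $M=K\delta^\gamma$ and $U=u_i/M$,
$$
\hat U_\delta(z_0)-U(z_0)\ge\kappa,\qquad M\le Cb.
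$$
The function $U$ satisfies \eqref{normal} with $\mu=V_{2n}|_\Om$, $\epsilon=2$ and $\eta=CK^{-n}$. Fix a constant $0<\theta\le1/2$ with $\theta M\le C_1b/8$, and put, for $|z|\le2$,
$$
W=(1-\theta)\frac{H_i-H^*}M+\theta\Big(\hat U_\delta-U-\frac\kappa2\Big).
$$
Then $U+W$ is psh, $W\le1$ and $W(z_0)\ge\theta\kappa/2$. By \eqref{edge}, $W<0$ for $|z|\ge3/2$. So $v=U+\max\{W,0\}$, extended by $U$, is admissible for $U$.

Where $W>0$ we have $\hat U_\delta-U>\kappa/2$. There, Lemma \ref{scale}(1) gives $\Delta_1v\ge\theta\Delta_1\hat U_\delta\ge c\delta^{-2}$. By Proposition \ref{core}(i), $K\le C$.
\end{proof}

Finally we show that neither term in $\min\{\alpha/2,\epsilon/(nq)\}$ can be increased. Let $\Om$ be the unit ball. The first example adapts to singular measures the quasi-homogeneous construction of \cite{Pl05,GKZ08}. The second is classical.

\begin{example}\label{ex1}
Let $1<p\le\infty$ and $\mu=|z_1|^{\epsilon-2}dV_{2n}$. On $\Om$ this is a Hausdorff-Riesz measure of order $2n-2+\epsilon$. Given $\beta>\epsilon/(nq)$, choose an integer $N\ge1$ such that $\sigma:=N\epsilon+2n-2<nNq\beta$. Put
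$$
u=\Phi^{\beta/2},\qquad\Phi=|z_1|^2+|z'|^{2N}.
$$
The function $u$ is psh because $\log\Phi$ is. It is continuous, and real analytic away from the origin, so its boundary values are real analytic. Its Monge-Amp\`ere measure does not charge the origin. Hence $(dd^cu)^n=fd\mu$, with $f$ continuous away from $0$.

Let $T(z_1,z')=(2^{-N}z_1,z'/2)$. Then $u\circ T=2^{-N\beta}u$ and $\mu(TE)=2^{-\sigma}\mu(E)$, so $f\circ T=2^{\sigma-nN\beta}f$. For $p<\infty$, summing over the shells $T^j\{4^{-N}<\Phi\le1\}$ gives
$$
\int_\Om f^p\,d\mu\le C\sum_{j\ge0}2^{jp(\sigma/q-nN\beta)}<\infty .
$$
For $p=\infty$ the same relation shows that $f$ is bounded on $\Om$. However $u(z_1,0)=|z_1|^\beta$. Since $\beta$ can be arbitrarily close to $\epsilon/(nq)$, no exponent above $\epsilon/(nq)$ holds in general.
\end{example}

\begin{example}\label{ex2}
For $0<\alpha<2$, the function $u=-(1-\operatorname{Re}z_1)^{\alpha/2}$ is psh in $\Om$ and satisfies $(dd^cu)^n=0$. Its boundary values $-2^{-\alpha/2}|z-e_1|^\alpha$ belong to $\Cc^\alpha(\Omf)$. At the point $e_1$ it is not H\"older continuous of any exponent above $\alpha/2$.
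\end{example}

\end{document}
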